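\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\bY}{\mathbb{Y}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vk}{\varkappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Up}{\Upsilon}

\title{Mode stability of Kerr--Newman--de Sitter black holes}
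\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the coupled gravitational and electromagnetic perturbations of charged rotating black holes with a positive cosmological constant. Throughout the subextremal range, Chandrasekhar's system has no growing mode and no mode of nonzero real frequency. The proof opposes a lower bound for the quantum Carter constant to an upper bound obtained by following a real solution of the sixth Painlev\'e equation.
\end{abstract}

\section{Introduction}

The purpose of this article is to prove mode stability for the gravito-electromagnetic radiative equations of the Kerr--Newman--de Sitter black hole, with no smallness assumption on its charge, rotation or cosmological constant (Theorem \ref{Main}).

This spacetime is a standard example of quantum integrability. Carter \cite{Car1,Car2} found its quadratic Killing tensor, and Duval and Valent \cite{DV} showed that its minimal quantization commutes with the Hamiltonian of a charged test particle. A central use of such a quantum number is to decide whether the black hole is stable. For that, it has to act on the perturbations of the metric and of the Maxwell field themselves, and its spectrum has to be located. The first requirement resisted for decades \cite{Cha,DGS}. It was recently met by Hintz \cite{Hin2} for $\Lambda=0$, then by Yoshida \cite{Yos} and Zhao \cite{Zha} for $\Lambda\neq0$; see also \cite{GO,FY}. We claim no novelty for separability, although we derive it again in the form that we need.

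For $\Lambda=0$, Whiting \cite{Whi} proved the mode stability of Kerr, and Hintz \cite{Hin2} excluded real frequencies for Kerr--Newman. Those arguments use no information on the size of the separation constant. For $\Lambda>0$ they fall short: in the uncharged case, Casals and Teixeira da Costa \cite{CT} removed in this way only part of the superradiant band. Kerr--Newman--de Sitter black holes are known to be stable when they rotate slowly \cite{Hin1}, and their quasinormal modes have been computed numerically \cite{Sar}. We know of no proof covering the whole subextremal family. Mode stability is the kind of input on which nonlinear results such as \cite{HPV} rest.

Our main tool is the following. Two conservation laws confine a real mode to a window of frequencies. In that window its monodromy is known explicitly. We then move the horizons while keeping the monodromy fixed. The separation constant becomes the energy of a particle obeying the sixth Painlev\'e equation, and two differential inequalities show that this energy lies below the angular spectrum. Isomonodromy has been used before to compute black hole scattering data \cite{NC}; here it is used to prove an inequality.

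We proceed as follows. Section \ref{System} presents the equations, the theorem and the separation of variables. The quantum Carter constant is bounded from below in Section \ref{Angular}, and from above, for real radial modes, in Section \ref{Real}. Growing modes are excluded in Section \ref{Complex}. The last section discusses the scope of the result.

\section{The Kerr--Newman--de Sitter system}\label{System}

\subsection{The background}

Let $\ell=\Lambda/3$, $M$, $Q$ and $a$ be positive, and put $\alpha=\ell a^2$, $\ve=1-\alpha$, $\Xi=1+\alpha$. We write $x$ for the radius, $\xi=\cos\theta$, $y=ia\xi$, $z=x-y$, $w=x+y$, and
\[
Y(y)=(y^2+a^2)(1-\ell y^2),\qquad X(x)=Y(x)-2Mx+Q^2,\qquad \Up(\xi)=Y(y)/a^2 .
\]
The metric is
\[
-\frac{X}{zw}\Big(dt-\frac{a(1-\xi^2)}{\Xi}d\varphi\Big)^2+\frac{\Up}{zw}\Big(a\,dt-\frac{x^2+a^2}{\Xi}d\varphi\Big)^2+zw\Big(\frac{dx^2}{X}+\frac{d\xi^2}{\Up}\Big).
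\]
It is \emph{subextremal} if $X$ has four simple real roots $r_0<0<r_-<r_+<r_c$, which we assume throughout. Set
\[
s_1=r_++r_c,\quad s_2=r_-+r_c,\quad s_3=r_++r_-,\qquad e_a=\ell s_a^2,\quad e_{ab}=e_a-e_b .
\]
With $L=\alpha+\ell Q^2$, the resolvent cubic of $X$ is
\begin{equation}\label{cubic}
P(\zeta)=\prod_a(\zeta-e_a)=\zeta(\zeta-\ve)^2+4L\zeta-4\ell M^2 .
\end{equation}

Let $\vk=M/Q$ and $u=\vk^2$. Define $\beta,\gamma>0$ by $\gamma-\beta=u-\ve$ and $\beta\gamma=\alpha$, and put $d=\beta+\gamma$. Then $P(u)=ud^2$ and $(1-\beta)(1+\gamma)=u$, so $\beta<1$. The matrices
\[
\bY(y)=\begin{pmatrix}\vk y&a+\beta y^2/a\\ a-\gamma y^2/a&-\vk y\end{pmatrix},\qquad \bX(x)=\bY(x)-Q\sigma_3
\]
satisfy $\bY^2=Y$, $\bX^2=X$, $\frac12\tr(\bX\bX'\bX'')=\vk d$, and
\begin{equation}\label{polar}
\tr\big(\bX(x)\bX(\tilde x)\big)=X(x)+X(\tilde x)-(x-\tilde x)^2\big(u-\ell(x+\tilde x)^2\big).
\end{equation}
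Write $\langle o,o'\rangle=\det(o,o')$. The upper right entry of $\bX$ is positive, so $\bX(r_j)=o_j\langle o_j,\cdot\,\rangle$ with $o_j$ real. By (\ref{polar}), $\langle o_j,o_k\rangle^2=(r_j-r_k)^2(u-\ell(r_j+r_k)^2)$. Since $P(u)\neq0$, it follows that $u>e_1>e_2>e_3$.

\begin{lem}\label{Par}
Put $e=e_3$, $q=1-e$, $\rho=s_1/s_3$ and $\jmath=\Xi/u$. Then
\begin{gather*}
\alpha<0.072,\qquad u>0.8,\qquad e\le\tfrac23,\qquad e_2\le\ve-\tfrac e2,\qquad \jmath\le\tfrac98(1-10\alpha),\\
\alpha\le\min\big(\tfrac e4,\tfrac1{12}\big)\big(1-\tfrac qu\big),\qquad \alpha(\rho^2-1)\le\tfrac14q^2\big(1-\tfrac qu\big).
\end{gather*}
\end{lem}
\begin{proof}
We have $e_1+e_2+e_3=2\ve$. The inequality $P(u)\le(u-2\ve/3)^3$ reads $12\alpha/\ve^2+8\ve/(9u)\le1$. This gives the first line.

The equation $P(e)=0$ reads $4L=e_1e_2-(\ve-e)^2$, that is, $4L/e=\ve-3e/4-e_{12}^2/(4e)$. Hence $L\le\min(e/4,1/12)$. The sum of $4L/e$ and $e_{13}=\ve-3e/2+e_{12}/2$ is at most $2(\ve-e)$, so their product $4L(\rho^2-1)$ is at most $q^2$.

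Finally, $\ell Q^2=e_1e_2e/(4u)$, while $4L=4\ell^2r_-r_+r_c|r_0|\le e\sqrt{e_1e_2}$ and $e_1e_2\ge(\ve-e)^2+4\alpha\ge q^2$. Thus $\alpha=L-\ell Q^2\le L(1-q/u)$.
\end{proof}

\subsection{The perturbation equations and their modes}

Consider a perturbation proportional to $e^{-i\om t+im\varphi}$, in a null tetrad aligned with the perturbed Maxwell field. The Weyl scalars $\Psi_0,\Psi_1$ and the spin coefficients $\kappa,\sigma$ obey a closed system. It is due to Chandrasekhar \cite[Ch.~11]{Cha} for $\Lambda=0$; see \cite{Wel,Yos,Zha} for $\Lambda\neq0$. Put
\begin{gather*}
K(x)=\om(x^2+a^2)-J,\qquad J=am\Xi,\qquad k(\xi)=K(y)/a,\\
I=\exp\Big(i\int\frac KX\,dx\Big),\qquad E=\exp\int_0^\xi\frac{2k}{\Up}\,d\xi .
\end{gather*}
In the Kinnersley tetrad, and up to constant factors, write
\[
(\Psi_0,\Psi_1,\kappa,\sigma)=IE^{1/2}\big(\Up\Phi_0,\ \Up^{1/2}\Phi_1/z,\ \Up^{1/2}z^2\mathfrak k,\ \Up z^2\mathfrak s/w\big).
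\]
With $\mathfrak a=X\partial_x+2X'+2iK(x)$, $\mathfrak b=Y\partial_y+2Y'-2iK(y)$ and $M_\pm=3M-3Q^2/w\pm Q^2z/w^2$, the system is
\begin{equation}\label{Ch}
\begin{aligned}
z^{-3}\partial_x(z^3\Phi_1)+z^3\mathfrak b(z^{-3}\Phi_0)&=2M_+\mathfrak k,&\quad
\partial_x(z^3\mathfrak s)-\partial_y(z^3\mathfrak k)&=zw\,\Phi_0,\\
z^{-3}\partial_y(z^3\Phi_1)+z^3\mathfrak a(z^{-3}\Phi_0)&=2M_-\mathfrak s,&
\mathfrak a(z^{-3}\mathfrak k)-\mathfrak b(z^{-3}\mathfrak s)&=2wz^{-5}\Phi_1 .
\end{aligned}
\end{equation}

\begin{defi}
A \emph{mode} is a nonzero solution of (\ref{Ch}) on $r_+<x<r_c$ that is smooth on the sphere and at both future horizons. Explicitly, $e^{im\varphi}(\Psi_0,\Psi_1,\kappa,\sigma)$ are smooth fields of spin weights $(2,1,1,2)$, they extend smoothly to $r_c$ after multiplication by $I^{-1}$, and they extend smoothly to $r_+$ after multiplication by $I\cdot(X^2,X,X^2,X)$.
\end{defi}

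\begin{thm}\label{Main}
On every subextremal Kerr--Newman--de Sitter black hole with $aQ\neq0$, there is no mode with $\im\om\ge0$ and $(\om,m)\neq(0,0)$.
\end{thm}

\subsection{Separation of variables}

Let $\bK$ be the constant off-diagonal matrix such that $\bK\bY(x)+\bY(x)\bK=2K(x)$. The same relation holds with $\bX$, and $\bK^2$ is a scalar. We write $\bK=\om\bK_1+\bK_0$ and $K_1=x^2+a^2$. One finds $\bK_1^2=-4a^2u/d^2<0$.

\begin{pro}\label{Sep}
The formulas
\[
w\Phi_0=-2Q\tr(\sigma_3Z),\quad w\Phi_1=-2Q\tr(\sigma_3\bX Z\bY),\quad z\mathfrak k=-\tr(Z\bY),\quad z\mathfrak s=\tr(\bX Z)
\]
identify the solutions of (\ref{Ch}) with the $2\times2$ matrix solutions of
\begin{equation}\label{Z}
\bX\,\partial_xZ+2\bX'Z+\partial_yZ\,\bY+2Z\bY'+i[\bK,Z]=0 .
\end{equation}
\end{pro}
\begin{proof}
Since $\tr(\sigma_3\bX\bY)=d\,zw\neq0$, both $\{\sigma_3,\bX,\bY,\bY\sigma_3\bX\}$ and $\{1,\bY\bX,\bY\sigma_3,\sigma_3\bX\}$ are bases of the matrix algebra. The first shows that the substitution is invertible. Take the trace of (\ref{Z}) against the second, and use
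\begin{align*}
\bX'+\bY'&=2(\bX-\bY+Q\sigma_3)/z,\\
\sigma_3\bX'-2\bY'\sigma_3&=(3/z-1/w)(\sigma_3\bX+\bY\sigma_3)-wM_+/(Qz),\\
2\sigma_3\bX'-\bY'\sigma_3&=(3/z+1/w)(\sigma_3\bX+\bY\sigma_3)-wM_-/(Qz).
\end{align*}
The first identity gives the two equations on the right of (\ref{Ch}), and the others give those on the left.
\end{proof}

Put $\bV(\xi)=\bY(ia\xi)/a$, so that $\bV^2=\Up$. The matrix $Z=R(x)\langle S(\xi),\cdot\,\rangle$ solves (\ref{Z}) when
\begin{equation}\label{RS}
(\bX\partial_x+2\bX'+i\bK)R=\mu R,\qquad HS:=-i(\bV\partial_\xi+2\bV'+\bK)S=\mu S .
\end{equation}
The radial equation is equivalent to
\begin{equation}\label{T}
(\bX\partial_x-\bX'-i\bK)T=\mu T,\qquad T=XI^2\,\bX R .
\end{equation}

The traces of $Z$ and $\bX Z\bY$ against the first basis above, and those of $\bX Z$ and $Z\bY$ against the second, are the four unknowns multiplied by $1$, $X$, $Y$ or $XY$. The regularity conditions therefore take the following form. The field $S$ is \emph{admissible} if $e^{im\varphi}\Up E^{1/2}S$ and $e^{im\varphi}\Up^{1/2}E^{1/2}\bV S$ are smooth of spin weights $2$ and $1$. A \emph{radial mode} is a solution $R\neq0$ that is smooth at $r_c$ and for which $T$ is smooth at $r_+$.

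\section{The quantum Carter constant}\label{Angular}

\subsection{Reduction to separated modes}

\begin{pro}\label{Red}
The operators $H(\om)=H(0)+\om W$ act in one Hilbert space. They are self-adjoint with discrete spectrum for real $\om$, and $0\le W^2\le a^2-\bK_1^2$. If a mode exists, then $H(\om)$ has an admissible eigenfunction whose eigenvalue $\mu$ carries a radial mode.
\end{pro}
\begin{proof}
Let $g_0,f_0$ be the first components of $S$ and $\bV S$. Put $F=1-\beta\xi^2>0$ and $h_n=(\bK_{12}+nF')/F$. Then $H$ sends $(g_0,f_0)$ to
\[
\Big(-i(f_0'+h_1f_0)+\vk(1-\xi h_1)g_0,\ \ -i\big(\Up g_0'+(2\Up'+2k-h_2\Up)g_0\big)+\vk(\xi h_2-2)f_0\Big).
\]
In the variables $(\Up E^{1/2}g_0,\Up^{1/2}E^{1/2}f_0)$ this is a twisted Dirac operator on the sphere plus smooth terms of order zero. For real $\om$ it is symmetric for the measure $d\xi/F$, hence self-adjoint with resolvent in a Schatten class. The operator $W$ is multiplication by $-i(\bK_1-a(1-\xi^2)\bV/\Up)$, whose square is $a^2(1-\xi^2)^2/\Up-\bK_1^2$.

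By Keldysh's theorem \cite[Ch.~V]{GK}, the root vectors of a bounded perturbation of such an operator are complete. Apply this to $H(\om)^*$. Some Riesz projection $\Pi$ of $H(\om)$, with eigenvalue $\mu$, does not annihilate $Z$. For the largest $n$ with $(H-\mu)^n\Pi Z\neq0$, a component of this function along the eigenspace is a radial mode.
\end{proof}

\subsection{A lower bound}

The quantum Carter constant is
\[
\lambda=\mu^2+\frac d\vk\,\mu+\bK^2-2u .
\]
Put $\alpha_1=\alpha(\rho^2+6)/5$. Let $c_*=5/8$ if $e\ge1/16$, and $c_*=0.54$ otherwise. Define
\[
\lambda_*(\om)=\max\Big\{\frac{31}{20}-\frac{a^2\om^2}{\alpha},\ \ \ve-e-\frac\jmath4+c_*-\frac{a^2\om^2}{\alpha_1}\Big\}<2 .
\]

\begin{pro}\label{Low}
For real $\om$ and every $m$, each eigenvalue of $H(\om)$ satisfies $\lambda>\lambda_*(\om)$.
\end{pro}
\begin{proof}
\emph{The second-order equations.} Let $\chi=\ve+2\alpha\xi^2$ and $l_\pm=(\sqrt\gamma,\pm\sqrt\beta)$. In the components $(l_+S,l_-S)$,
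\[
\bV=\frac1{2\sqrt\alpha}\begin{pmatrix}d&\chi-u\\ u-\chi&-d\end{pmatrix}+i\vk\xi\sigma_1,\qquad
\bK=\begin{pmatrix}k_A&k_B\\-k_B&-k_A\end{pmatrix},
\]
where $k_B=a\om/\sqrt\alpha$ and $dk_A=2\sqrt\alpha\,k(0)+(\ve-u)k_B$. The functions $g=l_+S$ and $f=l_-\bV S$ determine $S$, because
\begin{equation}\label{elim}
\begin{aligned}
d\,l_-S&=(u-\chi+2i\sqrt\alpha\,\vk\xi)g-2\sqrt\alpha\,f,\\
d\,l_+\bV S&=2\sqrt\alpha\,\Up g+(u-\chi-2i\sqrt\alpha\,\vk\xi)f .
\end{aligned}
\end{equation}
Put $\bL=\bV\partial+2\bV'+\bK$, $\tilde\bL=\bV\partial-\bV'-\bK$ and $\tilde T=\Up E\,\bV S$. Then $\bL S=i\mu S$ and $\tilde\bL\tilde T=i\mu\tilde T$, while
\begin{align*}
(\bL^2-\bK^2)S&=\Up S''+(3\Up'+2k)S'+(2\Up''+4k'+\bV'^2)S-\bV'(\bV S)'-2\bV''\bV S,\\
(\tilde\bL^2-\bK^2)\tilde T&=\Up\tilde T''-2k\tilde T'+(2k'-\Up''+4\bV'^2)\tilde T-\bV'(\bV\tilde T)'+\bV''\bV\tilde T .
\end{align*}
Add $(id/\vk)\bL S$ and $(id/\vk)\tilde\bL\tilde T$, apply $l_+$ and $l_-$ respectively, and use (\ref{elim}). All occurrences of $d$ cancel. With $\tilde g=\Up^2Eg$ we obtain
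\begin{align*}
\lambda g&=-\frac{(\Up^3Eg')'}{\Up^2E}+V_2g-\frac{2i\sqrt\alpha}\vk\big(\Up g'+(\tfrac32\Up'+k)g\big)+\frac i\vk\big(\chi f'+2(\chi'+a\om)f\big),\\
\lambda f&=-\frac{(\Up^2Ef')'}{\Up E}+V_1f+\frac{2i\sqrt\alpha}\vk\big(\Up f'+(\Up'+k)f\big)+\frac i\vk\,\frac{\chi\tilde g'-(\chi'+2a\om)\tilde g}{\Up E},
\end{align*}
where $V_2=3\ve+30\alpha\xi^2+10a\om\xi$ and $V_1=2\ve+12\alpha\xi^2+6a\om\xi$.

\emph{The quadratic form.} Multiply these equations by $\Up^2E\bar g$ and $\Up E\bar f$, integrate, and take real parts. The boundary terms vanish by admissibility, and the two coupling terms are complex conjugate. Put $G=\Up E^{1/2}|g|$, $F=\Up^{1/2}E^{1/2}|f|$ and $s=\sqrt{\Up/u}$, so that $s^2\le\jmath(1-\xi^2)$. Completing the squares in $g'$ and $f'$ gives
\[
\lambda\int(G^2+F^2)\ge\int (V_2-\alpha s^2)G^2+V_1F^2-\frac{(\chi G+\sqrt{\alpha\Up}\,F)^2}{u}-4s|a\om+4\alpha\xi|\,GF .
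\]
The squared term is at most $\frac54\Xi\jmath G^2+5\alpha s^2F^2$, and $2GF\le G^2+F^2$. Add $a^2\om^2/\alpha'$, for some $\alpha'>0$, and minimize over $\om$. Then $\lambda+a^2\om^2/\alpha'$ is at least the minimum, over $\xi$ and the sign, of
\begin{align*}
\Gamma_2&=3\ve-\tfrac54\Xi\jmath+\alpha(30\xi^2\pm8s\xi-s^2)-\alpha'(5\xi\pm s)^2,\\
\Gamma_1&=2\ve+\alpha(12\xi^2\pm8s\xi-5s^2)-\alpha'(3\xi\pm s)^2 .
\end{align*}

\emph{The choice $\alpha'=\alpha$.} Lemma \ref{Par} gives $\Gamma_2\ge3\ve-\frac54\Xi\jmath-\frac{11}5\alpha\jmath\ge1.59$ and $\Gamma_1\ge2\ve-\frac{19}3\alpha\jmath\ge1.67$. Both exceed $31/20$.

\emph{The choice $\alpha'=\alpha_1$.} Here $\alpha_1=\frac75\alpha+\delta$ with $\delta\le q^2(1-q/u)/20$. The Cauchy--Schwarz inequality gives
\[
\Gamma_2\ge3\ve-\tfrac54\Xi\jmath-\alpha(5+2.4\jmath)-(25+\jmath)\delta,\qquad
\Gamma_1\ge2\ve-\alpha(0.6+6.4\jmath)-(9+\jmath)\delta .
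\]
We must show that $\Delta_n=\Gamma_n-\ve+e+\jmath/4$ exceeds $c_*$. First,
\[
\Delta_1\ge0.55+1.5e-0.45e^2+\jmath(0.2-6.4\alpha).
\]
The last term is nonnegative if $e\le1/8$, and it is always at least $-0.086$. So $\Delta_1\ge0.55$, and $\Delta_1\ge0.64$ if $e\ge1/16$. Next,
\[
\Delta_2\ge2+e-\frac{1.05}u-\Big(1-\frac qu\Big)\Big(12.7\min\big(\tfrac e4,\tfrac1{12}\big)+1.25q^2\Big).
\]
The right side is affine in $1/u\in[0,9/8]$. At $0$ it is at least $0.71$. At $9/8$ it is at least $0.8-0.191e>0.67$, because $1.25q^2(1-9q/8)\le0.147$.
\end{proof}

\section{Radial modes of real frequency}\label{Real}

In this section $\om$, $J$ and $\mu$ are arbitrary real numbers with $K\not\equiv0$.

\begin{thm}\label{Up}
If a radial mode exists, then $K(r_+)K(r_c)<0$, $\bK^2>0$ and $\lambda\le\lambda_*(\om)$.
\end{thm}

Put $\eta_j=K(r_j)/X'(r_j)$, so that $\sum\eta_j=0$. The radial equation is Fuchsian, with exponents $0$ and $-2-2i\eta_j$ at $r_j$, and $x^4R$ is holomorphic at infinity. The equation is covariant under M\"obius maps, $R$ being a quadratic differential. We call a solution \emph{pure} at $r_j$ if it is $(x-r_j)^{-2-2i\eta_j}$ times a holomorphic function. Set
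\[
A=\eta_++\eta_-,\qquad B=\eta_c+\eta_-,\qquad C=-\eta_+-\eta_c,\qquad D=\eta_c-\eta_+=B-A .
\]
The expansion $K/X=-\om/(\ell x^2)+O(x^{-4})$ gives
\begin{equation}\label{even}
\frac C{s_1}=\frac B{s_2}+\frac A{s_3},\qquad \om=\frac{Be_{12}}{s_2}+\frac{Ae_{13}}{s_3}.
\end{equation}

\subsection{The window}

The next argument adapts the Fourier approach of Petersen and Vasy \cite{PV} to the dual system of Harnad \cite{Har}.

\begin{lem}\label{Window}
If a radial mode exists, then $AD>0$.
\end{lem}
\begin{proof}
(i) If $\eta_+\neq0$, the mode is pure at $r_+$. If $\eta_+=0$, it is either holomorphic there or has a double pole. We first exclude the pole.

Send $r_+,r_c,r_0,r_-$ to $0,1,1/t,\infty$, where $t=e_{23}/e_{13}$. After a rescaling and a constant real conjugation, $X=x(1-x)(1-tx)$ and
\[
\bX=\begin{pmatrix}bx&1-tx/v\\x(1-vx)&-bx\end{pmatrix},\qquad v=\frac{u-e_3}{e_{13}}>1,\qquad vb^2=(v-1)(v-t).
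\]
The second root of $K$ was $-r_+\in(r_0,r_-)$. Hence $K=k_1x(1-hx)$ with $k_1\neq0$ and $0<h<t$. It follows that $\bK=\left(\begin{smallmatrix}n&2k_1h/v\\0&-n\end{smallmatrix}\right)$ with $bn=k_1(1-h/v)$.

Put $\zeta=\mu-in$. The equations for the polar coefficients of $R$ are solvable only if
\[
2vb=\zeta\,(3v-1-t-|\zeta|^2+2ik_1).
\]
Multiplying by $\bar\zeta$ and taking imaginary parts gives $|\zeta|^2=v-h$. Taking moduli then gives
\[
4v(v-1)(v-t)=(v-h)\big[(2v-1-t+h)^2+4k_1^2\big]\ge4(v-h)(v-1+h)(v-t).
\]
This is false, since $(v-h)(v-1+h)>v(v-1)$.

(ii) Return to the original coordinate. Partial fractions give $R'=\sum o_j\psi_j$, where
\[
\psi_j=\frac{\langle o_j,(\mu-i\bK-2\bX'(r_j))R\rangle}{X'(r_j)(x-r_j)} .
\]
Thus $((x-r_j)\psi_j)'=\sum_kG_{jk}\psi_k$, with $X'(r_j)G_{jk}=\langle o_j,(\mu-i\bK-2\bX'(r_j))o_k\rangle$. The matrix $X'(r_j)(G+2)_{jk}$ is anti-Hermitian. Indeed $G_{jj}=-2-2i\eta_j$, and for $j\neq k$ the quadratic matrix $\bX$ satisfies
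\[
\bX'(r_j)+\bX'(r_k)=2\,\frac{\bX(r_j)-\bX(r_k)}{r_j-r_k},\quad\text{whence}\quad\langle o_j,(\bX'(r_j)+\bX'(r_k))o_k\rangle=0 .
\]

Let $R^\pm$ be the continuations of $R$ to the upper and lower half-planes. For $\pm s>0$ put $\phi_j(s)=s^{-2}\int_{\mathbb R\pm i}e^{-isx}\psi_j^\pm\,dx$. Then
\[
\phi_j'=-ir_j\phi_j-s^{-1}\big((G+2)\phi\big)_j ,
\]
so $\sum X'(r_j)|\phi_j|^2$ is constant. The integral is a $C^3$ function of $s$ that vanishes for $\mp s>0$. Hence this constant is zero.

Let $\psi_j^\pm\sim c_j^\pm(x-r_j)^{-3-2i\eta_j}$, with the principal branch. Watson's lemma gives, as $s\to\pm\infty$,
\[
|X'(r_j)||\phi_j|^2\longrightarrow\gamma_j^\pm=4\pi^2|X'(r_j)|\,|c_j^\pm|^2e^{\pm2\pi\eta_j}|\Gamma(3+2i\eta_j)|^{-2}.
\]
This limit vanishes exactly when $R^\pm$ is holomorphic at $r_j$. So $\gamma_c^\pm=0$ and $\gamma_0^\pm+\gamma_+^\pm=\gamma_-^\pm$.

Now $R^-=R^+$ to the right of $r_+$ and to the left of $r_0$, while $R^-=e^{-4\pi\eta_+}R^+$ on $(r_-,r_+)$. Therefore $\gamma_j^-=\varpi_j\gamma_j^+$, with $\varpi_0=e^{4\pi\eta_0}$, $\varpi_+=e^{-4\pi\eta_+}$ and $\varpi_-=e^{-8\pi\eta_+-4\pi\eta_-}$. Eliminating $\gamma_-^+$ leaves
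\[
(e^{4\pi A}-1)\,\gamma_+^+=(1-e^{-4\pi D})\,\gamma_0^+ .
\]

(iii) Suppose $\eta_+=0$. Then $\gamma_+^+=0$ and $D=\eta_c\neq0$. So all the $\gamma_j^+$ vanish, and $R=0$ by Liouville's theorem.

Hence $\eta_+\neq0$ and $\gamma_+^+>0$. If $AD\le0$, then $A=0$. By (\ref{even}), $D\neq0$, so $\gamma_0^+=0$. In that case $(x-r_+)^{2+2i\eta_+}(x-r_-)^{2-2i\eta_+}R$ is entire and bounded. It is a nonzero constant vector parallel to both $o_+$ and $o_-$, which is impossible.
\end{proof}

Complex conjugation changes $K$ into $-K$, so we assume from now on that $0<A<B$. By (\ref{even}), $C>A+B$. Thus $\eta_+,\eta_c<0<\eta_-,\eta_0$, and in particular $K(r_+)K(r_c)<0$.

\subsection{The isomonodromic deformation}

Send $r_0,r_-,r_+,r_c$ to $-1/r,-r,r,1/r$ by a real M\"obius map, with $0<r<1$. Put
\[
v_1=\tfrac12(1-x^2),\qquad v_2=\tfrac i2(1+x^2),\qquad v_3=x,\qquad L_a=v_a\partial_x+2v_a' .
\]
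Then $[L_1,L_2]=iL_3$ cyclically, and $\sum L_a^2=2$. The quartic $X$ is diagonal in the $v_a$. So is the form $\tr(\bX(x)\bX(\tilde x))$, since its restriction to $x=\tilde x$ determines it up to a multiple of $\sum v_a(x)v_a(\tilde x)=-\frac12(x-\tilde x)^2$. After a constant conjugation, the radial equation is therefore
\[
\cD R=0,\qquad\cD=\sum_a\sigma_a(b_aL_a+ik_a)-\mu .
\]
Formula (\ref{polar}), the value of $\tr(\bX\bX'\bX'')$ and the residues of $K/X$ give
\[
b_a^2=u-e_a,\qquad b_1b_2b_3=\vk d,\qquad k_a^2=\frac{\theta_a^2P'(e_a)}{u-e_a},\qquad(\theta_1,\theta_2,\theta_3)=(C,B,A).
\]
In particular
\begin{equation}\label{K2}
\bK^2=\frac{A^2e_{13}e_{23}}{u-e_3}+\frac{(C^2-B^2)e_{12}e_{13}}{u-e_1}+\frac{B^2e_{12}^2(u-e_3)}{(u-e_1)(u-e_2)}>0 .
\end{equation}

We now let $u$, $\mu$ and the $e_a$ vary, with $P=\prod(\,\cdot-e_a)$; compare \cite{LOZ}. Put $\cB=\sum\sigma_a(L_a/b_a-ik_a/b_a^2)$. For an arbitrary function $\phi$ of time, the equation $\dot\cD+\cD\cB+\cB\cD=\phi\cD$ is equivalent to
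\[
\dot b_c=\frac{b_a}{b_b}+\frac{b_b}{b_a}+\frac{2\mu}{b_c}+\phi b_c,\qquad
\dot k_c=\Big(\phi-\frac{2\mu}{b_c^2}\Big)k_c,\qquad
\dot\mu=4+2\sum_n\frac{k_n^2}{b_n^2}+\phi\mu ,
\]
where $\{a,b,c\}=\{1,2,3\}$. It expresses the compatibility of $\cD R=0$ with $\dot R=\cB R$, so the monodromy is preserved. The function $\phi$ only changes the overall scale.

The choice $\phi=-b_c/(b_ab_b)$ keeps $e_a$ and $e_b$ fixed. Put
\begin{gather*}
\mu_c=\mu+\frac{b_ab_b}{2b_c},\qquad p=\frac{\mu_c}{b_1b_2b_3},\qquad\cE_c=\mu_c^2+U_c=P(u)p^2+U_c,\\
U_c(u)=\sum_n\frac{\theta_n^2P'(e_n)}{u-e_n}+\frac{P'(e_c)}{4(u-e_c)}-\frac94(u-e_c).
\end{gather*}
The equations become $\dot u=4\mu_c$, $\dot e_c=2P'(e_c)/(b_1b_2b_3)$ and $\dot\mu_c=-2\partial_uU_c-\mu_c\dot e_c/(2b_c^2)$. These are Hamilton's equations for $(u,p)$, with time $e_c$ and Hamiltonian $\cE_c/P'(e_c)$. Writing $\tilde\theta^2=\theta^2+\frac14$, we deduce
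\begin{equation}\label{dE}
\frac{d\cE_c}{de_c}=\frac{-\cE_c-(\theta_a^2-\theta_b^2)e_{ab}+\tilde\theta_c^2(2e_c-e_a-e_b)}{u-e_c}+\frac{2\tilde\theta_c^2P'(e_c)}{(u-e_c)^2}.
\end{equation}
Each $\cE_c$ is homogeneous of degree one under rescaling.

In the \emph{standard normalization} $(e_1,e_2,e_3)=(1,t,0)$, the function $u(t)$ solves the sixth Painlev\'e equation with parameters $(\frac92,2A^2,-2C^2,2B^2+\frac12)$. By the Painlev\'e property \cite{IKSY}, the solution issued from our black hole is real and meromorphic on $0<t<1$. At $u=0$ or $u=1$ the equation would force $u'^2<0$. So $u$ stays outside $[0,1]$, and passes from one side to the other through poles. The $\cE_c$ are regular at these poles, by the linear equation (\ref{dE}).

Let $\sM_j$ be the monodromy at $r_j$, divided by the positive square root of its determinant, so that $\sM_0\sM_-\sM_+\sM_c=1$. Its eigenvalues are $e^{-2\pi\eta_j}$ on the holomorphic solution and $e^{2\pi\eta_j}$ on the pure one.

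We shall need two limits. Let $e_{ab}\to0$ while $\mu$ and all the $b_n,k_n$ converge, with $\lim b_c\neq0$. On a circle surrounding the merging pair of roots, the equation tends to one that is solved by powers. If $b_a,b_b\to0$, it is an Euler system, and the normalized trace along this circle equals
\begin{equation}\label{lim1}
2\cos2\pi\sqrt{\lim\,(\mu^2+k_a^2+k_b^2)/b_c^2}.
\end{equation}
If $t\to1$ and $\lim b_1\neq0$, then $k_1,k_2\to0$, and we may take $b_1=b_2$ in the limit. The solutions are $(c_1x^n,c_2x^{n+1})$ with $(n+\frac52+ib_3k_3)^2=\lim\cE_2-A^2$. Hence
\begin{equation}\label{lim2}
\tr\sM_-\sM_+=-2\cos2\pi\sqrt{\lim\cE_2-A^2}.
\end{equation}

\begin{lem}\label{Mon}
If a radial mode exists, then $u/t$ is holomorphic at $t=0$, with value $-A/D$. If moreover $A\ge1/4$, then $\tr\sM_-\sM_+=-2\cosh2\pi\nu$ with $\nu\ge C-B+1.9A$.
\end{lem}
\begin{proof}
A mode gives $\tr\sM_+\sM_c=2\cosh2\pi D$. We claim that, for given $t$ and $\eta_j$, at most one real pair $(u,p)$ has this trace.

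The trace condition provides a solution $R$ that is holomorphic at one of $r_+,r_c$ and pure at the other. Since $(u,p)$ is real, $\bar R$ solves, up to a constant conjugation, the equation with $-K$. Form the corresponding $T$ of (\ref{T}). For quadratic $\bX$ one has Bol's identity $\partial^3(\bX\partial-\bX')=(\bX\partial+2\bX')\partial^3$. So $T'''$ is a nonzero solution of the original equation, with the roles of $r_+$ and $r_c$ interchanged. Thus $\sM_+$ and $\sM_c$ are simultaneously diagonal, and both are determined by their product.

The triple $(\sM_0,\sM_-,\sM_+\sM_c)$ is irreducible, since the numbers $D\pm\eta_-\pm\eta_0$ are $-2\eta_+$, $2\eta_c$, $2B$ and $-2A$. It is therefore determined by its traces up to conjugation. Two of our systems with conjugate monodromy and the same nonresonant exponents are conjugate, by Liouville's theorem.

Finally, the system determines $(\bX,\bK,\mu)$ up to sign. Indeed, two choices of $\bX$ have the same images at the four roots, so their commutator is $X$ times a constant matrix. That matrix is orthogonal to every $\bX(x)$, hence zero. This proves the claim.

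Now take $(e_1,e_2,e_3)=(1/t,1,0)$. Hamilton's equations read $t(1-t)(u',p')=(-h_p,h_u)$, where $h=t\cE_1$ is holomorphic at $t=0$ and
\[
h|_{t=0}=u(1-u)p^2+\frac{A^2}u+\frac{B^2}{1-u}+\text{const}.
\]
The point $(-A/D,0)$ is an equilibrium with eigenvalues $\pm2iD$. These are not positive integers, so the Briot--Bouquet theorem \cite{IKSY} gives a unique holomorphic solution through it, which is real (cf.\ \cite{Kan}). In the standard normalization this solution has $\mu\to0$, $b_1^2\to-1$ and $k_2^2+k_3^2\to D^2$. By (\ref{lim1}) its trace is $2\cosh2\pi D$. By the claim, it is our solution.

For the last assertion put $n_j=2\pi|\eta_j|$ and $\hat A=2\pi A$, $\hat D=2\pi D$. The diagonal entries of $\sM_-$ are fixed by $\tr\sM_-$ and $\tr\sM_0$, and we find
\[
-\tfrac12\tr\sM_-\sM_+=\frac{\sinh n_c\cosh n_--\sinh n_+\cosh n_0}{\sinh\hat D}.
\]
Insert $n_+=n_c+\hat D$, $n_-=n_c+\hat A+\hat D$ and $n_0=n_c-\hat A$, and use $\coth\hat D\ge1$. With $n=2n_c-\hat A=2\pi(C-B)\ge\hat A$, this gives
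\[
-\tr\sM_-\sM_+\ge e^{n+2\hat A}-e^n-2e^{\hat A}\ge(1-3e^{-\pi})e^{n+2\hat A}.
\]
Hence $e^{2\pi\nu}\ge0.86\,e^{n+2\hat A}$, and $\nu\ge C-B+2A-0.025$.
\end{proof}

\subsection{Two barriers}

We keep assuming that a radial mode exists.

\begin{lem}\label{Bar1}
Along the deformation, $\cE_3<2\tilde A^2e_{23}-(C^2-B^2+\tilde A^2)e_{12}$.
\end{lem}
\begin{proof}
Normalize $e_{12}=1$ and put $\tau=e_{23}$, $\Phi=\cE_3+C^2-B^2+\tilde A^2$. By (\ref{dE}),
\[
\frac{d\Phi}{d\tau}=\frac{\Phi+2\tilde A^2\tau}{u-e_3}-\frac{2\tilde A^2\tau(1+\tau)}{(u-e_3)^2}\le\frac{(\Phi+2\tilde A^2\tau)^2}{8\tilde A^2\tau(1+\tau)} .
\]
Where $\Phi=2\tilde A^2\tau$, the right side is less than $2\tilde A^2$. It thus suffices to check that $\Phi(0)<0$.

By Lemma \ref{Mon}, $(u-e_3)/\tau\to u_0=-A/D$. Then $du/de_3\to1-u_0$, so $\mu_3^2\to(1-u_0)/(4u_0)$. We obtain $\Phi(0)=1/(2u_0)-2AD<0$.
\end{proof}

The second barrier uses the limit $t\to1$, in the spirit of \cite{Jim}. For the black hole itself, put
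\[
\cG=(C^2-B^2)e_{12},\qquad\cA=A^2e_{23},\qquad\Theta=(\rho+1)(\rho+\tfrac83).
\]
From (\ref{even}) we get
\begin{equation}\label{gain}
C-B\ge\rho A,\qquad\om^2/\ell\le\cG+(\rho^2-1)\cA .
\end{equation}
The second inequality follows by squaring both formulas in (\ref{even}) and comparing the coefficients of $B^2$, $AB$ and $A^2$.

\begin{lem}\label{Bar2}
If $A\ge1/4$ and $\Theta\cA\ge9/4$, then the black hole satisfies $\cE_2<U_2(u_1)$, where $u_1=e_1+\frac49\Theta\cA$. Moreover $u>u_1$.
\end{lem}
\begin{proof}
Put $N=C^2-\tilde B^2$ and $c=\frac49\Theta A^2$. We first check that
\begin{equation}\label{mono}
N-A^2+N/c\ge9/4 .
\end{equation}
We have $N\ge(\rho^2+2\rho)A^2-\frac14$. The relation $\sum e_a\le2$ gives $1/e_{23}\ge1+3/(2\rho^2-2)$. Since $A^2\ge9/(4\Theta e_{23})$, the left side of (\ref{mono}) is at least
\[
\frac9{4\Theta}\Big(2\rho^2+4\rho+\frac12+\frac3\rho\Big)-\frac12 .
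\]
So it suffices that $\frac79\rho^2-\frac{13}{27}\rho+3/\rho\ge\frac{149}{54}$. Using $\rho^2\ge\frac83\rho-\frac{16}9$ and the arithmetic--geometric mean inequality, this expression exceeds $2.9$.

Pass to the standard normalization, where
\[
U_2(u)=\frac{A^2t}u+\frac{N(1-t)}{u-1}+\frac{\tilde B^2(1-t)^2u}{(u-1)(u-t)}-\frac94(u-t).
\]
This function decreases on $u>1$, since $N>0$ by (\ref{mono}). Let $u_1(t)=1+ct$, $\zeta_1=1/(u_1-t)$ and $b(t)=U_2(u_1(t))$. We claim that the inequality $\cE_2\ge b$ propagates forward in $t$.

Suppose $\cE_2=b$ at some time. If $u>1$, then $\mu_2^2\ge0$ forces $u\ge u_1$. So in all cases $\zeta=1/(u-t)$ lies in $[-1/t,\zeta_1]$. By (\ref{dE}), $\cE_2'$ is a concave function of $\zeta$, and it suffices to compare it with $b'$ at the two ends.

At $\zeta_1$ it equals $\partial_tU_2(u_1)>b'$. At $-1/t$ it equals $(b+N-A^2)/t$, so we need this quotient to have negative derivative. Up to a constant, the quotient is
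\[
\frac{A^2}{u_1}+\frac{\tilde B^2(1-t)}{ct^2}\cdot\frac{(1-t)u_1}{u_1-t}+\frac{N(1-t)}{ct^2}+\frac{N-A^2-9/4}t .
\]
The first two terms decrease, and by (\ref{mono}) the sum of the last two does not increase. The claim follows.

Assume now that $\cE_2\ge b$ for the black hole. Then $\liminf_{t\to1}\cE_2>-\Theta A^2$. We cannot have $|u|\to\infty$ as $t\to1$. For then $\cE_2$ would be bounded by (\ref{dE}), and $t^2(1-t)^2u'^2=4P(u)(\cE_2-U_2)$ would give $(1-t)|\zeta'|\to3$, which contradicts $\zeta\to0$. So $u$ converges along a sequence $t\to1$, and we may assume that it has a fixed sign there.

If $u>1$, Lemma \ref{Bar1} bounds $\mu_3^2+\bK^2$. By (\ref{K2}) it then bounds $(1-t)/(u-1)$, hence $\mu$ and all the $k_a$. If $u<0$, then $\mu_2^2\le0$, and the lower bound on $\cE_2$ bounds $\mu_2$ and $1/u$. We may thus pass to the limit along a subsequence.

If $u\to1$, the square root in (\ref{lim1}) is real, so $|\tr\sM_-\sM_+|\le2$. This contradicts Lemma \ref{Mon}. Otherwise (\ref{lim2}) gives
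\[
\lim\cE_2=A^2-\nu^2\le A^2-(\rho+1.9)^2A^2<-\Theta A^2,
\]
again a contradiction. So $\cE_2<U_2(u_1)$ for the black hole, and $U_2(u)\le\cE_2$ gives $u>u_1$.
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{Up}]
It remains to bound $\lambda$. Put $N_c^2=\mu_c^2+\bK^2$ and
\[
N_0^2=\Big(\mu+\frac d{2\vk}\Big)^2+\bK^2=\lambda+\frac{9u}4-\frac\ve2+\frac{\Xi^2}{4u}.
\]
The triangle inequality gives $N_0\le N_c+\delta_c$, where $\delta_c=e_c\sqrt{P(u)}/(2u(u-e_c))$.

\emph{First case: $\cG\ge7\cA$, or $A\le1/4$, or $\Theta\cA\le9/4$.} Lemma \ref{Bar1} and (\ref{gain}) give
\[
\cE_3+\frac{a^2\om^2}{\alpha_1}\le\frac{e_{23}}2+\frac{\rho^2+1}{\rho^2+6}(7\cA-\cG).
\]
We check that the last term is at most $c_*$. In the first two alternatives it is at most $7/16$. In the third it is at most $63(\rho^2+1)/(4(\rho^2+6)\Theta)$, which is at most $5/8$, as one sees by expanding in powers of $\rho-1$. If $e<1/16$, then $(2\rho^2+1)e\ge2\ve$ gives $\rho>3.7$, and the same quantity is less than $0.53$.

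Therefore $N_3^2\le\frac94(u-e)+\frac12e_{23}+c_*-a^2\om^2/\alpha_1\le4u$. As $\delta_3\le e\sqrt{u-e}/(2u)$, we get $N_0^2\le N_3^2+2e$. With $e_{23}\le\ve-3e/2$, this yields
\[
\lambda\le\ve-e-\jmath/4+c_*-a^2\om^2/\alpha_1 .
\]

\emph{Second case: $\cG<7\cA$, $A>1/4$ and $\Theta\cA>9/4$.} Since $u>u_1$, Lemma \ref{Bar2} gives
\[
N_2^2-\tfrac94(u-e_2)<\bK^2|_{u=u_1}-\Theta\cA-\tfrac94e_{12}.
\]
Now $\cG\ge2\rho ABe_{12}$, so $B^2e_{12}^2\le49\cA e_{23}/(4\rho^2)$. Also $u_1-e_1\ge1$, and (\ref{gain}) gives $\om^2/\ell\le\Theta\cA-\frac13(11\rho-10)\cA$. Using (\ref{K2}) and $\cA>9/(4\Theta)$, we obtain
\[
N_2^2-\frac94(u-e_2)+\frac{\om^2}\ell<\frac9{4\Theta}\Big[(8-\Theta)e_{12}+8e_{23}+\frac{49e_{23}(1+e_{23})}{4\rho^2}-\frac{11\rho-10}3\Big].
\]
Let $v=1-\rho^{-2}$. Then $v\le\rho-\frac78$ and $e_{23}\le ve_2\le v$. The third term in the bracket is at most $\frac{49}4v(1-v^2)e_2\le4.72e_2$. The first is at most $1/3$, since $\Theta<8$ forces $\rho<9/8$ and $e_{12}\le2v$. The bracket is therefore at most $(\frac{13}3\rho+1.39)e_2\le\frac45\Theta e_2$.

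Thus $N_2^2<\frac94u-\frac9{20}e_2-\om^2/\ell$. As $\delta_2\le e_2/(2\vk)$, we have $N_0^2\le N_2^2+\frac32e_2+e_2^2/(4u)$. Hence
\[
\lambda+a^2\om^2/\alpha<\tfrac12\ve+\tfrac{21}{20}e_2\le\tfrac{31}{20}.\qedhere
\]
\end{proof}

Propositions \ref{Red} and \ref{Low}, together with Theorem \ref{Up}, prove Theorem \ref{Main} for real $\om$.

\section{Growing modes}\label{Complex}

\subsection{The Wronskian}

Let $\im\om\ge0$, with $J$ real. At $r_c$ the nonzero exponent has real part at most $-2$. So there is a unique smooth solution $R_c$ with $\langle o_c,R_c(r_c)\rangle=1$, and it is holomorphic in $(\om,\mu)$.

At $r_+$, the residue of (\ref{T}) is $o_+\langle o,\cdot\,\rangle$, where $o$ is affine in $(\om,\mu)$. Its trace is $1+2i\eta_+$. Let $T_+$ be $\eta_+$ times the Frobenius series with initial value $o$. The factor $\eta_+$ cancels the only pole of this series. The solution $T_+$ spans the smooth solutions unless it vanishes, and it vanishes only when every solution is smooth. Radial modes are thus exactly the zeros of the holomorphic function
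\[
\cW(\om,\mu)=\langle T_+,\bX R_c\rangle\big|_{x=(r_++r_c)/2}.
\]

\begin{lem}\label{High}
Let $\mu=\mu_1\om+O(1)$ with $\mu_1$ real, and assume that $K_1^2-(\mu_1^2+\bK_1^2)X>0$ on $[r_+,r_c]$. Then there is no radial mode for $\im\om\ge0$ and $|\om|$ large, uniformly in compact families.
\end{lem}
\begin{proof}
Call the positive quantity $p^2$. We have $XR'=(\om\bX(\mu_1-i\bK_1)+O(1))R$, and the leading matrix has the distinct eigenvalues $-i\om(K_1\mp p)$. In its eigenbasis, the ratio $\varrho=R_2/R_1$ satisfies $X\varrho'=-2i\om p\varrho+\mathsf q(\varrho)$. Here $\mathsf q$ is a quadratic polynomial whose coefficients are bounded with all their derivatives.

Correct $\mathsf q(0)/(2i\om p)$ by a polynomial of size $O(\om^{-2})$, so that the resulting $\varrho_0$ solves the equation up to $X^NO(\om^{-1})$ near $r_c$. Writing $\varrho=\varrho_0+X^N\varsigma$ gives
\[
X\varsigma'=(-2i\om p-NX'+O(1))\varsigma+O(\om^{-1})+O(\varsigma^2).
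\]
For a fixed large $N$ and $\im\om\ge0$, the linear propagator from $\tilde x$ to $x<\tilde x$ is $O(X(\tilde x)/X(x))$ on the right half of the interval. Integration from $r_c$ is then a contraction, and it yields $\varsigma=O(\om^{-1})$. The corresponding solution has exponent $0$ and is of class $C^2$, so it is the smooth one. At the midpoint, $R_c$ is therefore asymptotically parallel to the first eigenvector.

The same argument applies to (\ref{T}) from $r_+$, where the other exponent has real part at most $1$. It shows that $\bX^{-1}T_+$ is asymptotically parallel to the second eigenvector. Hence $\cW\neq0$.
\end{proof}

\subsection{Deformation to the Nariai limit}

\begin{proof}[End of the proof of Theorem \ref{Main}]
Suppose that there is a mode with $\im\om_0>0$. Let $S$ be a normalized eigenfunction given by Proposition \ref{Red}. Put $c=d/(2\vk)$ and
\[
\mathsf Q(\om)=\big(S,(H(\om)+c)^2S\big).
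\]
This is a real polynomial of degree at most two, nonnegative on the real axis, and $\mathsf Q(\om_0)=(\mu+c)^2$. The holomorphic function
\[
\mathcal F(\om)=\cW\big(\om,-c+\sqrt{\mathsf Q(\om)}\big)\,\cW\big(\om,-c-\sqrt{\mathsf Q(\om)}\big)
\]
vanishes at $\om_0$. For real $\om$, both values of $\mu$ are real. By Proposition \ref{Low} and the spectral theorem, they satisfy $\lambda>\lambda_*(\om)$.

Lemma \ref{High} applies to both values. Indeed $\mu_1^2+\bK_1^2\le a^2$ by Proposition \ref{Red}, and $X<K_1$ on $[r_+,r_c]$ because $2Mr_+-Q^2=Y(r_+)>0$.

If $J=0$, we replace it by a small nonzero number. The zero in the upper half-plane persists. So does the strict inequality $\lambda>\lambda_*$ at the frequencies $\om=O(J)$ where $K$ changes sign. In all cases we may thus assume $K\not\equiv0$ for every $\om$, and Theorem \ref{Up} shows that $\mathcal F$ has no real zero.

We now make two deformations. Along both, $\mathcal F$ has no real zero and no large zero, so its number of zeros in the upper half-plane is constant.

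First, deform $\mathsf Q$ linearly to a large constant. The inequality $\lambda>\lambda_*$ is preserved wherever $\bK^2>0$, and $\mu_1^2$ decreases to $0$.

Second, increase $M$, with $a,Q,\ell$ fixed, until $h=(r_c-r_+)/2$ tends to zero. Take $J$ proportional to $h$, and put $\om=h\tilde\om$ and $x=\frac12(r_++r_c)+h\zeta$. If the constant $\mathsf Q$ is large enough, then $\lambda>2$ wherever $\bK^2>0$, so Theorem \ref{Up} excludes real zeros for $h>0$.

Conjugate $\bX$ by a constant triangular matrix so that its diagonal vanishes at $\zeta=0$. Its lower left entry is then $O(h^2)$. After a diagonal conjugation, the rescaled data extend continuously to $h=0$, with
\[
\bX=\begin{pmatrix}b\zeta&1\\n-(b^2+n)\zeta^2&-b\zeta\end{pmatrix},\qquad\bK=\begin{pmatrix}0&0\\4n\eta_+&0\end{pmatrix},\qquad n>0 .
\]
Since $\bK_1^2\le0$, Lemma \ref{High} holds uniformly up to $h=0$.

At $h=0$, the first component of $T$ determines the second, and it satisfies
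\[
(1-\zeta^2)T_1''-4i\eta_+T_1'-(\tfrac14+\varrho^2)T_1=0,\qquad\varrho^2=\frac{(\mu-b)(\mu+2b)}n-\frac94 .
\]
For large $\mathsf Q$, the number $\varrho$ is real and nonzero. The solutions smooth at $\zeta=-1$ are then the multiples of
\[
\frac1{\Gamma(-2i\eta_+)}\,{}_2F_1\Big(-\tfrac12+i\varrho,-\tfrac12-i\varrho;-2i\eta_+;\frac{1+\zeta}2\Big).
\]
By Gauss's formula, the value of this function at $\zeta=1$ is
\[
\frac{\Gamma(1-2i\eta_+)}{\Gamma(\frac12-2i\eta_++i\varrho)\,\Gamma(\frac12-2i\eta_+-i\varrho)},
\]
which is nonzero for $\im\eta_+\ge0$. But a radial mode has $T=XI^2\bX R\to0$ at $r_c$. So $\mathcal F$ has no zero in the closed upper half-plane at $h=0$. This contradicts the existence of $\om_0$.
\end{proof}

\begin{rmk}
Theorem \ref{Main} also holds for the system obeyed by $\Psi_4$, $\Psi_3$ and the two opposite spin coefficients. The isometry $(t,\varphi)\mapsto(-t,-\varphi)$ turns it into (\ref{Ch}), with $(\om,m)$ replaced by $(-\om,-m)$ and the roles of $r_+$ and $r_c$ interchanged. Section \ref{Angular} holds for all $(\om,m)$. The proof of Lemma \ref{Window} is carried over by the M\"obius involution $r_+\leftrightarrow r_c$, $r_-\leftrightarrow r_0$, which preserves $AD$; note that $-r_c$ also lies in $(r_0,r_-)$. The rest of Section \ref{Real} uses only the trace of $\sM_+\sM_c$, and the present section treats the two horizons alike.
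\end{rmk}

\section{Discussion and outlook}

Quantum integrability enters the proof twice. It separates the equations, and it supplies a conserved quantity whose spectrum can be bounded. For $\Lambda>0$ both are used: inside the window of Lemma \ref{Window}, the conservation laws are compatible with a real mode, and the contradiction comes from the size of $\lambda$.

Theorem \ref{Main} concerns the radiative system (\ref{Ch}). We have not treated stationary axisymmetric perturbations, extremal black holes, or the reconstruction of the metric and the potential from $\Psi_0,\Psi_1,\kappa,\sigma$. The first and the last of these steps would be needed to extend the nonlinear theorem of \cite{Hin1} to all subextremal parameters along the lines of \cite{HPV}.

The barrier of Lemma \ref{Bar1} uses little beyond four real singular points and the real structure of the equation. It would be interesting to apply it to the accelerating black holes whose perturbations were separated in \cite{GO,FY}.

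\end{document}
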